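# Crossing probabilities for the critical Ising model and other minimal models with free boundary conditions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find and prove the analogue of Cardy's formula for spin clusters of the critical planar Ising model with free boundary conditions. This crossing probability was measured by Langlands, Lewis and Saint-Aubin and proved conformally invariant by Benoist, Duminil-Copin and Hongler. We express it as a Coulomb gas integral and, in closed form, through modular forms.

The formula is one case of a theorem about target-independent SLE$_\kappa(\rho_-;\rho_+)$ at the speeds $\kappa=4q/(q\pm1)$, $q\ge3$, of the unitary minimal models. For a discrete family of weights, the point at which the curve first hits a boundary arc has the law of one particle in a finite Coulomb gas with two species of screening charge. The theorem also gives the crossing probability of the conformal loop ensemble at each $\kappa=4q/(q-1)$, and the hitting law of the continuum spin interface of the three-state Potts model.

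## I. Introduction

Let $\Omega$ be a Jordan domain with boundary points $a,b,c,d$ in counterclockwise order. The conformal map onto the upper half-plane $\mathbb H$ that sends $a,b,d$ to $\infty,0,1$ sends $c$ to some $z\in(0,1)$. The extremal distance between the sides $(b,c)$ and $(d,a)$ is
$$r=\frac{F(1-z)}{F(z)},\qquad F(z):={}_2F_1(\tfrac12,\tfrac12;1;z).\tag{1}$$
Equivalently, $\Omega$ is conformally an $r\times1$ rectangle in which these two sides have length one. We seek the probability that a cluster of a critical lattice model joins them. For percolation, the answer is the formula of Cardy [2], proved by Smirnov [3].

For other models, the answer depends on the boundary condition. Flores and Kleban [1] treat boundary conditions that alternate from side to side. Every corner then carries a second-order null-state equation, which they solve with Coulomb gas integrals. The resulting crossing formulas are developed in [4–6]; see also [7]. Flores and Kleban also single out the *exceptional speeds* $\kappa=4q/q'$ and ask why these correspond to the minimal models of conformal field theory (CFT). For Ising spins with alternating $+/-/+/-$ sides, the crossing probability is [8, 9]
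$$P_{\rm alt}=\int_0^z\frac{[x(1-x)]^{2/3}}{(1-x+x^2)^2}\,dx\ \Big/\int_0^1\frac{[x(1-x)]^{2/3}}{(1-x+x^2)^2}\,dx .\tag{2}$$

If the whole boundary is free, then no interface is forced to start at a corner, and these equations are unavailable. Langlands, Lewis and Saint-Aubin [10] measured the Ising crossing probability in this setting and found a decay exponent close to $1/6$. Lapalme and Saint-Aubin [11] proposed a sixth-order differential equation for it and fitted three free constants to simulations. Benoist, Duminil-Copin and Hongler [12] proved that the scaling limit exists and is conformally invariant. We know of no earlier exact formula for it.

Their result involves the SLE$_\kappa(\rho_-;\rho_+)$ curve $\gamma$ from $a$. In $\mathbb H$, with $a=0$ and target $\infty$, its Loewner maps $g_t$ are driven by
$$dW_t=\sqrt\kappa\,dB_t+\sum_\pm\frac{\rho_\pm\,dt}{W_t-V^\pm_t},\qquad dV_t^\pm=\frac{2\,dt}{V_t^\pm-W_t},\qquad W_0=0,\quad V_0^\pm=0^\pm .\tag{3}$$
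The sign $+$ refers to the side $(a,b)$. We always assume that
$$\rho_++\rho_-=\kappa-6,\qquad -2<\rho_\pm<\kappa/2-2 .\tag{4}$$
Let $J$ be the open arc $(b,d)$, which contains $c$. Aim $\gamma$ at a point of $J$, and let $X$ be the first point of $\overline J$ that it hits. By (4), the law $\mathbb P$ of $\gamma$ up to that time does not depend on the target [13].

**Theorem 1** ([12]). *Consider the critical Ising model with free boundary conditions on square-lattice approximations of $\Omega$. As the mesh tends to zero, the probability that a path of $+$ spins joins $(b,c)$ to $(d,a)$ converges to $\Pi:=\mathbb P(X\in(b,c))$, where $\kappa=3$ and $\rho_\pm=-3/2$.*

Our first result evaluates this limit. Below, $\eta$ is the Dedekind function, $E_4$ is the Eisenstein series of weight four with constant term one, and $P_{\rm alt}(s)$ is (2) at extremal distance $s$.

**Theorem 2.** *The Ising crossing probability with free boundary conditions has the following two expressions.*

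1. *In terms of the cross-ratio,*
$$\Pi=\frac{\Gamma(1/3)^3}{2\pi\,\Gamma(1/4)^4}\int_0^z\!\int_0^\infty\!\!\int_0^\infty\frac{[v(1-v)]^{2/3}\,(1+s+t)^{3/2}\;ds\,dt\,dv}{\sqrt{s(1+s)t(1+t)}\,(v+s)^2(1-v+t)^2}.\tag{5}$$

2. *In terms of the aspect ratio,*
$$\Pi=\eta(ir)^2\left[\mathcal A+\frac{\pi^2}{36}\int_r^\infty(s-r)\,\frac{E_4(is)}{\eta(is)^2}\,P_{\rm alt}(s)\,ds\right],\qquad \mathcal A=\frac{3\pi\,\Gamma(1/3)^3}{2^{1/3}\,\Gamma(1/4)^4}=0.8323\ldots\tag{6}$$
*In particular, $\Pi\sim\mathcal A\,e^{-\pi r/6}$ as $r\to\infty$.*

In section II, we state the general result, theorem 4, which gives the law of $X$ at each speed $\kappa=4q/(q\pm1)$ with $q\ge3$. We prove it in section III. In section IV, we deduce theorem 2 and give the formulas for random cluster and Potts interfaces. The appendix contains the calculation that leads from (5) to (6).

Our integrands are those of Dotsenko and Fateev [14], and their use as SLE martingales follows [13, 15]. Writing one SLE as a mixture of others over the position of a force point is an idea used by Dubédat [16] and Zhan [17]. The new step is to mix over a whole gas of force points. We choose the gas so that its total mass factors into three conformally invariant constants at the moment when the curve hits $J$.

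## II. Coulomb gas integrals at the exceptional speeds

We normalize charges as SLE force-point weights. Two points $x,x'$ with charges $e,e'$ contribute the factor $|x-x'|^{ee'/2\kappa}$, and a charge $e$ has conformal weight $\Delta(e):=e(e+4-\kappa)/4\kappa$. Thus
$$\Delta(e+e')=\Delta(e)+\Delta(e')+\frac{ee'}{2\kappa},\qquad \Delta(\kappa-4-e)=\Delta(e),\qquad \Delta(\kappa)=\Delta(-4)=1 .\tag{7}$$

A crossing probability has weight zero at each corner, so we put the weight-zero charge $\kappa-4$ at $b$ and at $d$. We then add $q'-2$ screening charges $u_i$ of charge $\kappa$ and $q-2$ screening charges $v_j$ of charge $-4$. The added charges sum to
$$2(\kappa-4)+(q'-2)\kappa-4(q-2)=q'\kappa-4q .\tag{8}$$
This vanishes exactly at the exceptional speed $\kappa=4q/q'$, which motivates the following definition.

**Definition 3.** Let $q\ge3$ be an integer, $q'=q\pm1$, and $\kappa=4q/q'$. Choose integers $m_\pm\ge0$ with $m_++m_-=q-3$. Let $n_\pm:=m_\pm$ if $q'=q-1$, and let $n_\pm:=m_\pm+1$ if $q'=q+1$. Set
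$$\rho_\pm:=2m_\pm-\frac{\kappa n_\pm}2,\qquad \alpha_\pm:=\frac{2(\rho_\pm+2)}\kappa .\tag{9}$$
Write $S(u,v):=\prod_{i<k}|u_i-u_k|^{\kappa/2}\prod_{j<l}|v_j-v_l|^{8/\kappa}\prod_{i,j}|u_i-v_j|^{-2}$, and define
$$\mathcal J(z):=\int S(u,v)\prod_{i=1}^{q'-2}|u_i(1-u_i)|^{\kappa/2-2}\prod_{j=1}^{q-2}[v_j(1-v_j)]^{8/\kappa-2}\,du\,dv .\tag{10}$$
The domain of integration is
$$u_1<\dots<u_{n_+}<0<v_1<\dots<v_{q-2}<1<u_{n_++1}<\dots<u_{q'-2},\qquad v_{m_++1}<z .$$
Finally, on $\Xi_\pm:=\{-1<u_1<\dots<u_{n_\pm}<0<v_1<\dots<v_{m_\pm}\}$, let
$$k_\pm:=S(u,v)\prod_i(1+u_i)^{\rho_\pm/2}|u_i|^{\kappa/2-2}\prod_j(1+v_j)^{-2\rho_\pm/\kappa}\,v_j^{8/\kappa-2},\qquad K_\pm:=\int_{\Xi_\pm}k_\pm .\tag{11}$$
If there are no variables, then $K_\pm=1$.

We have $n_++n_-=q'-2$. Also, $\alpha_\pm$ equals $(m_\pm+1)/q$ if $q'=q+1$ and $1-(m_\pm+1)/q$ if $q'=q-1$. Hence $0<\alpha_\pm<1$, and (4) holds.

**Theorem 4.** *With the parameters of definition 3, the following are true.*

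1. *$\mathcal J(1)$ is finite and equals $K:=K_+K_-\,\mathrm B(1-\alpha_+,1-\alpha_-)$, where $\mathrm B$ is the beta function.*
2. *$\mathbb P(X\in(b,c))=\mathcal J(z)/K$. That is, $X$ has the law of the particle $v_{m_++1}$ in the gas (10).*

Table I lists the cases of greatest physical interest. The first row is Cardy's formula.

| Interface | $\kappa$ | $(q,q')$ | $(m_+,m_-)$ | $(\rho_+,\rho_-)$ | Integrations |
|---|---|---|---|---|---|
| percolation | $6$ | $(3,2)$ | $(0,0)$ | $(0,0)$ | 1 |
| Ising spin | $3$ | $(3,4)$ | $(0,0)$ | $(-3/2,-3/2)$ | 3 |
| $Q=2$ random cluster | $16/3$ | $(4,3)$ | $(1,0)$ | $(-2/3,0)$ | 3 |
| three-state Potts spin | $10/3$ | $(5,6)$ | $(2,0)$ | $(-1,-5/3)$ | 7 |
| $Q=3$ random cluster | $24/5$ | $(6,5)$ | $(3,0)$ | $(-6/5,0)$ | 7 |

*Table I. Special cases of theorem 4.*

We end this section with the convergence of (11). This is where the restriction $q'=q\pm1$ is needed.

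**Lemma 5.** *$K_+$ and $K_-$ are finite.*

*Proof.* We drop the subscript $\pm$. The distance between two particles of the same species is at most the larger of their moduli, and it appears with a positive exponent. The distance $v_j-u_i$ is at least the larger modulus, and it appears with a negative exponent. Also, $1+v_j$ is comparable to $\max(1,v_j)$.

Hence, for each ordering of the numbers $|u_i|$, $v_j$ and $1$, the integrand is at most a constant times $\prod_i(1+u_i)^{\rho/2}$ times a monomial in the moduli. The factors $(1+u_i)^{\rho/2}$ are integrable, because $\rho>-2$, and they matter only where $|u_i|$ is comparable to one. In logarithmic coordinates, it therefore suffices to check the scaling exponent of the monomial, including the differentials, in two situations.

First, scale $k$ of the $u_i$ and $l$ of the $v_j$ to zero together, where $(k,l)\ne(0,0)$. By (7), the exponent is
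$$\Delta(\kappa-4+k\kappa-4l)=\frac\kappa4\Big(k-l-\frac{\sigma l}q\Big)\Big(k-l-\frac{\sigma(l+1)}q\Big),\qquad\sigma:=q'-q=\pm1 .$$
If $l=0$, then both factors are positive. If $1\le l\le q-3$, then both lie strictly between the same two consecutive integers. So the exponent is positive.

Second, scale $l\ge1$ of the $v_j$ to infinity together. The exponent is $-l(1-\alpha+4l/\kappa)$, which is negative. In both situations the integral converges. ∎

## III. Screening charges as force points

In this section, we prove theorem 4. We treat the charges of (10) as additional force points and show that they steer the curve to $v_{m_++1}$. We then show that averaging over their positions restores the original curve.

We use four standard facts about SLE$_\kappa$ with several boundary force points. The *cumulative weight* at a boundary point is the sum of the weights between it and the starting point, on its side of the curve.

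- **(S1)** If all cumulative weights exceed $-2$, then the driving equation has an instantaneously reflecting solution in integral form, unique in law. It generates a continuous curve that tends to the target [18, theorems 1.3 and 2.2].
- **(S2)** Almost surely, this curve avoids every open arc along which the cumulative weight is at least $\kappa/2-2$ [16, lemma 15; 18, lemma 5.2 and remark 5.3].
- **(S3)** Give the target the weight that makes all weights sum to $\kappa-6$, and give unmarked points weight zero. Then we may regard another boundary point as the target without changing the law of the curve, up to time change, until the two targets are hit or separated [13].
- **(S4)** Under (4), a given boundary point other than $a$ and the target is almost surely not hit [19].

We work in $\mathbb H$ with $a=0$, $d<0<b$, and target $\infty\in J$. Distances to arcs are spherical. We let $\tau_\delta$ be the first time that $\gamma$ is within distance $\delta$ of $\overline J$. By (S1) and (S4), $X=\lim_{\delta\to0}\gamma(\tau_\delta)$ exists and lies in $J$ almost surely.

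### A. The weighted curve

Let $y=(u,v)$ be an ordered configuration with $n_+$ of the $u_i$ in $(a,b)$, the other $n_-$ in $(d,a)$, and all $v_j$ in $J\setminus\{\infty\}$, numbered starting from $b$. Write $v^*:=v_{m_++1}$. We call $b$, $d$, the $u_i$ and the $v_j$ *marks*, and we denote them by $x_k$ and their charges by $e_k$. Let $\Gamma_y\supset\overline J$ be the smallest closed arc that contains all marks and does not contain $a$. Define
$$Z(W,V^\pm;x):=\prod_{k<l}|x_k-x_l|^{e_ke_l/2\kappa}\prod_k|x_k-W|^{e_k/\kappa}|x_k-V^-|^{e_k\rho_-/2\kappa}|x_k-V^+|^{e_k\rho_+/2\kappa},$$
$$M_t(y):=Z(W_t,V_t^\pm;g_t(x))\prod_ig_t'(u_i)\prod_jg_t'(v_j).\tag{12}$$

By (4) and (8), the exponents involving $x_k$ sum to $-2\Delta(e_k)$, and those involving any one of $W,V^-,V^+$ sum to zero. Therefore the measure $Z\,du\,dv$ is Möbius invariant. In particular, sending $a,b,d$ to $\infty,0,1$ turns
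$$\mu(dy):=M_0(y)\,du\,dv$$
into the measure integrated in (10).

Let $\mathbb Q_y$ be the law of SLE$_\kappa$ from $a$ to $v^*$ with weights $\rho_\pm$ at $a^\pm$ and weight $e_k$ at each mark other than $v^*$. We compute its cumulative weights on the $\pm$ side. After $k\ge1$ of the $u_i$, the weight is $\rho_\pm+k\kappa$. After the corner and $l\le m_\pm$ of the $v_j$, it is, by (9),
$$\rho_\pm+n_\pm\kappa+(\kappa-4)-4l=\kappa-4-\rho_\pm+4(m_\pm-l).\tag{13}$$
By (4), all of these numbers exceed $\kappa/2-2$.

Until $\gamma$ meets $\Gamma_y$, the function $Z$ is smooth in $(W,V^-,V^+)$, even where these points collide. Itô's formula, as in [13], gives
$$\frac{dM_t}{M_t}=\frac1{\sqrt\kappa}\sum_k\frac{e_k}{W_t-g_t(x_k)}\,dB_t .$$
Moreover, $M_t$ is bounded while $\gamma$ stays a fixed distance from $\Gamma_y$. Weighting by it adds the drift of a force point of weight $e_k$ at each mark. The weights still sum to $\kappa-6$, so (S3) identifies the weighted law with $\mathbb Q_y$. Letting the fixed distance tend to zero, we find
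$$M_0(y)\,\mathbb Q_y\big[H;\ \gamma[0,T]\cap\Gamma_y=\emptyset\big]=\mathbb E\big[H\,M_T(y);\ \gamma[0,T]\cap\Gamma_y=\emptyset\big]\tag{14}$$
for every stopping time $T$ and every nonnegative functional $H$ of $\gamma[0,T]$.

**Lemma 6.** *Under $\mathbb Q_y$, the curve almost surely meets $\Gamma_y$ only at its final point $v^*$.*

*Proof.* By (S1), (S2) and (13), we only need to exclude the two endpoints of $\Gamma_y$. By symmetry, it suffices to exclude that the right endpoint $x>0$ is the first of them to be hit.

Choose a closed subarc $\Gamma'\subset\Gamma_y$ that omits $x$ but contains $\infty$ and all other marks. Fix a small $\delta>0$, and let $T_h$ be the first time that $|\gamma-x|\le h$. Let $\mathcal E_h$ be the event that $T_h<\infty$ and that $\gamma[0,T_h]$ avoids both $\Gamma_y$ and the $\delta$-neighborhood of $\Gamma'$. Because $\gamma$ is continuous, it suffices to show that $\mathbb Q_y(\mathcal E_h)\to0$ as $h\to0$ for each such $\delta$.

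On $\mathcal E_h$, the map $g:=g_{T_h}$ extends conformally to the $\delta$-neighborhood of $\Gamma'$. By the distortion theorem, every factor of (12) that involves a mark other than $x$ is bounded uniformly in $h$. For the remaining factors, we have
$$g'(x)\le1,\qquad g(x)-V^+\asymp h\,g'(x),\qquad g(x)-W=O(h),\qquad g(x)-V^-\asymp1 .$$
The second estimate is Koebe's theorem, applied after Schwarz reflection. The third holds because the segment from the tip to $x$ separates the preimage of $[W,g(x)]$ from infinity and lies in a half-disk of radius $h$. The fourth holds because the diameter of the hull is bounded above and below.

If $x$ is one of the $u_i$, then it follows that
$$M_{T_h}\le C\,g'(x)\,h\,[h\,g'(x)]^{\rho_+/2}\le C\,h^{1+\rho_+/2}.$$
Otherwise $x=b$ and $n_+=0$. This forces $\kappa>4$ and $\rho_+=0$, so $M_{T_h}\le C\,h^{1-4/\kappa}$. In both cases the exponent is positive, and (14) gives $\mathbb Q_y(\mathcal E_h)\to0$. ∎

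### B. The domain just before the hitting time

At time $\tau_\delta$, let $\varphi_\delta$ be the conformal map from the unexplored domain onto $\mathbb H$ that sends the tip, $b$ and $d$ to $\infty$, $0$ and $1$. The two original force points go to $-\epsilon_+$ and $1+\epsilon_-$ for some $\epsilon_\pm\in(0,\infty]$. The next lemma is deterministic.

**Lemma 7.** *Suppose that $\gamma$ is continuous and first meets $\overline J$ at $X\in J$. Let $O_+\in[a,b)$ and $O_-\in(d,a]$ be the extreme points of these arcs that it has touched by then. As $\delta\to0$, the following are true.*

1. *$\epsilon_\pm\to0$, $\ \varphi_\delta(X)/\epsilon_+\to\infty$, and $(1-\varphi_\delta(X))/\epsilon_-\to\infty$.*
2. *On the open arc from $O_+$ through $b$ to $X$, the function $\varphi_\delta/\epsilon_+$ converges pointwise to a strictly increasing function with values in $(-1,\infty)$. The same is true of $(1-\varphi_\delta)/\epsilon_-$ on the arc from $O_-$ through $d$ to $X$.*

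*Proof.* Stop $\gamma$ at $X$. Let $D$ be the component of $\mathbb H\setminus\gamma$ adjacent to $b$, and fix $w\in D$. A shortest segment from $\gamma(\tau_\delta)$ to $J$ is a crosscut of the unexplored domain, and it shrinks to $X$ as $\delta\to0$.

To exit the unexplored domain through the boundary arc from $X$ through $d$ to the tip, a Brownian motion from $w$ must therefore enter a vanishing neighborhood of $X$. The harmonic measure of this arc thus tends to zero. For the same reason, the harmonic measure of each subinterval of $(O_+,X)$ tends to its harmonic measure in $D$, which is positive. The harmonic measure of the arc from the tip to $O_+$ tends to that of the rest of $\partial D$, which is also positive.

Now map the unexplored domain onto the unit disk, sending $w$ to $0$ and $b$ to $1$. The images of $O_+$ and of the points of $(O_+,X)$ converge to distinct points. The images of $X$, $d$ and the tip converge to one common point, distinct from all of these. The function $\varphi_\delta/\epsilon_+$ is the Möbius coordinate with values $-1,0,\infty$ at $O_+$, $b$ and the tip. It therefore converges as stated in item 2, and it tends to infinity at $X$ and at $d$. Its value at $d$ is $1/\epsilon_+$. The argument on the other side is the same. ∎

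### C. Proof of theorem 4

We first express $M_{\tau_\delta}(y)\,du\,dv$ in new coordinates. By (12) and Möbius invariance, its image under $\varphi_\delta$ is $Z\,du\,dv$ with the tip at infinity. The factors involving the tip drop out by (8). The condition $\gamma[0,\tau_\delta]\cap\Gamma_y=\emptyset$ says that the images of the $u_i$ lie in $(-\epsilon_+,0)$ and $(1,1+\epsilon_-)$.

We sort the charges into three groups.

- The *plus cluster* consists of the force point at $-\epsilon_+$ and all marks between $a$ and $v^*$ on the plus side. We describe its screening charges by their values $\xi_+\in\Xi_+$ under $\varphi_\delta/\epsilon_+$.
- The *minus cluster* is defined in the same way, with coordinates $\xi_-\in\Xi_-$ given by $(1-\varphi_\delta)/\epsilon_-$.
- The remaining particle has coordinate $\zeta:=\varphi_\delta(v^*)\in(0,1)$.

By (13), the $\pm$ cluster has total charge $\kappa-4-\rho_\pm$. By (7), the exponents of the pairs inside it sum to
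$$\Delta(\kappa-4-\rho_\pm)-\Delta(\rho_\pm)-(m_\pm+n_\pm)=-(m_\pm+n_\pm).\tag{15}$$
This cancels the Jacobian $\epsilon_\pm^{m_\pm+n_\pm}$. So the pairs inside the cluster contribute exactly $k_\pm(\xi_\pm)\,d\xi_\pm$, with no power of $\epsilon_\pm$. The exponents between the cluster and $v^*$ sum to $-2(\kappa-4-\rho_\pm)/\kappa=-\alpha_\mp$. Therefore
$$M_{\tau_\delta}\,du\,dv=\Theta_\delta\;k_+(\xi_+)\,k_-(\xi_-)\,\zeta^{-\alpha_-}(1-\zeta)^{-\alpha_+}\,d\xi_+\,d\xi_-\,d\zeta .\tag{16}$$
Here $\Theta_\delta$ is the product of the factors between different groups, divided by its value when the clusters are collapsed to $0$ and $1$.

Next, we introduce a cutoff. Let $\chi:\Xi_+\times\Xi_-\to[0,1]$ be continuous with compact support. Choose $L\ge2$ so that all coordinates have modulus at most $L/2$ on this support, and set
$$\chi_\delta:=\chi(\xi_+,\xi_-)\,\mathbf 1\{L\epsilon_+\le\zeta\le1-L\epsilon_-\},$$
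with $\chi_\delta:=0$ if either $\epsilon_\pm$ is infinite. Where $\chi_\delta\ne0$, the plus cluster lies within $\zeta/2$ of $0$, and the minus cluster lies within $(1-\zeta)/2$ of $1$. So the marks are automatically in the correct order, and $\Theta_\delta$ is bounded by a deterministic constant. Also, $\Theta_\delta\to1$ pointwise when $\epsilon_\pm\to0$.

Fix $\delta_0>0$ and a bounded nonnegative functional $H$ of $\gamma[0,\tau_{\delta_0}]$. For $\delta<\delta_0$, we apply (14) to $H\chi_\delta$ with $T=\tau_\delta$ and integrate over $y$. By lemma 6, the event on the left side of (14) has probability one. Under $\mathbb P$, lemma 7 gives $\epsilon_\pm\to0$ almost surely. So (16) and dominated convergence yield
$$\lim_{\delta\to0}\int\mathbb Q_y[H\chi_\delta]\,\mu(dy)=\mathbb E[H]\;\mathrm B(1-\alpha_+,1-\alpha_-)\int\chi\,k_+k_-\,d\xi_+\,d\xi_- .\tag{17}$$

Under $\mathbb Q_y$, we have $X=v^*$, and the curve swallows no $u_i$ before it reaches $v^*$. By lemma 7, $(\xi_+,\xi_-)$ converges almost surely to a point $\xi^0\in\Xi_+\times\Xi_-$, and the indicator in $\chi_\delta$ is eventually one. Thus $\chi_\delta\to\chi(\xi^0)$.

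Take $H=1$ in (17), apply Fatou's lemma, and let $\chi$ increase to one. This shows that the mass $\mathcal J(1)$ of $\mu$ is at most $K$, which is finite by lemma 5. We may therefore use bounded convergence on the left side of (17). Letting $\chi$ increase to one again gives
$$\int\mathbb Q_y[H]\,\mu(dy)=K\,\mathbb E[H].\tag{18}$$

With $H=1$, this is item 1. Because $\delta_0$ is arbitrary, (18) also shows that $K^{-1}\int\mathbb Q_y\,\mu(dy)=\mathbb P$ as laws of the curve stopped at $X$. Under $\mathbb Q_y$ we have $X=v^*$, so under $\mathbb P$ the point $X$ has the law of $v^*$ under $\mu/K$. This is item 2. ∎

In CFT terms, (15) says that the corner and its screening charges turn the charge $\rho_\pm$ into its conjugate, which has the same conformal weight. Identity (18) gives the screening charges a probabilistic meaning as hidden force points of the interface.

## IV. Crossing probabilities

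### A. Ising spin clusters

*Proof of theorem 2.* Take $(q,q')=(3,4)$, so that $m_\pm=0$, $n_\pm=1$, $\rho_\pm=-3/2$ and $\alpha_\pm=1/3$. Then $K_\pm=\mathrm B(1/4,1/2)$, and
$$K=\mathrm B(\tfrac14,\tfrac12)^2\,\mathrm B(\tfrac23,\tfrac23)=\frac{2\pi\,\Gamma(1/4)^4}{\Gamma(1/3)^3}.$$
With $u_1=-s$ and $u_2=1+t$, theorems 1 and 4 give item 1.

For item 2, write $p:=z(1-z)$ and define
$$\Lambda f:=f+\frac{36\,p^{4/3}}{1-p}\,\frac d{dz}\Big(p^{2/3}\frac{df}{dz}\Big).\tag{19}$$
In the appendix, we prove that
$$\Lambda\Pi=P_{\rm alt},\qquad\text{and}\qquad\Pi\sim\frac{3\pi^2}K\,z^{1/6}\quad\text{as }z\to0 .\tag{20}$$

The substitution $f=p^{1/6}h$ turns $\Lambda f=0$ into the hypergeometric equation $(ph')'=h/4$. So the kernel of $\Lambda$ is spanned by $p^{1/6}F(z)$ and $p^{1/6}F(1-z)$. By (1) and the classical identity $\eta(ir)^2=(p/16)^{1/6}F(z)$, it is also spanned by $\eta(ir)^2$ and $r\,\eta(ir)^2$.

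Let $\psi(r):=\eta(ir)^{-2}$. The second-order operator $f\mapsto\partial_r^2(\psi f)/\partial_r^2\psi$ has the same kernel as $\Lambda$, and both operators fix the constant function $1$. Hence they are equal. Ramanujan's identity for the derivative of $E_2$ gives $\partial_r^2\psi=(\pi^2/36)E_4(ir)\psi$. So (20) becomes
$$\partial_r^2(\psi\Pi)=\frac{\pi^2}{36}\,E_4(ir)\,\psi\,P_{\rm alt}.$$

As $r\to\infty$, we have $z\sim16e^{-\pi r}$ and $\psi\sim e^{\pi r/6}$. The right side is therefore $O(e^{-3\pi r/2})$, and by (20), $\psi\Pi\to16^{1/6}\cdot3\pi^2/K=\mathcal A$. Integrating twice from infinity gives (6). ∎

### B. Random cluster models

For $\kappa\in(4,8)$, the conformal loop ensemble CLE$_\kappa$ [20] is the continuum model of cluster boundaries in the critical random cluster model with free boundary conditions and $Q=4\cos^2(4\pi/\kappa)$. The speeds $\kappa=4q/(q-1)$ correspond to the Beraha numbers $Q=4\cos^2(\pi/q)$.

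**Corollary 8.** *Let $q\ge3$ and $\kappa=4q/(q-1)$. The probability that some loop of CLE$_\kappa$ in $\Omega$ touches both $(a,b)$ and $(c,d)$ equals $1-\mathcal J(z)/K$, with $(m_+,m_-)=(q-3,0)$.*

*Proof.* These parameters give $(\rho_+,\rho_-)=(\kappa-6,0)$. The curve $\gamma$ aimed at $c$ is then a branch of the exploration tree that defines CLE$_\kappa$ [20, 21]. It follows, in order, the outer arcs of the loops attached to $(a,c)$ that are not hidden behind other such loops. Each arc runs from the loop's first contact point on $(a,c)$ to its last.

If $\gamma$ reaches $(c,d)$ before $(b,c)$, then it does so on a loop whose first contact point lies in $(a,b)$. Conversely, a loop that touches both $(a,b)$ and $(c,d)$ is not hidden, and $\gamma$ follows it to $(c,d)$ before reaching $(b,c)$. So the event in question is $\{X\in(c,d)\}$, and theorem 4 applies. ∎

For example, at $Q=2$ the probability that no loop touches both sides is proportional to
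$$\int_{u<0<v_1<v_2<z}\frac{|u(1-u)|^{2/3}\,(v_2-v_1)^{3/2}\;du\,dv_1\,dv_2}{\sqrt{v_1(1-v_1)v_2(1-v_2)}\,(v_1-u)^2(v_2-u)^2}.$$
Convergence of the boundary-touching lattice loops to CLE$_{16/3}$ is proved in [22]. Convergence of random cluster interfaces and whole-plane loops for $1\le Q\le4$ is announced in [23]. The related problem of connectivities among four boundary *points* of a CLE is treated in [24].

### C. Three-state Potts spin clusters

Color each cluster of CLE$_{24/5}$ red with probability $1/3$, independently. The interface that has red on its left is SLE$_{10/3}(-5/3;-1)$ [21]. It hits $(b,c)$ before $(c,d)$ when a red crossing joins $(d,a)$ to $(b,c)$. By theorem 4, this hitting event has probability $\mathcal J(z)/K$, with the parameters in the fourth row of table I.

Assuming convergence of the $Q=3$ random cluster model to CLE$_{24/5}$, this curve is the scaling limit of the spin interface of the three-state Potts model with free boundary conditions [25].

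## V. Summary

Theorem 4 gives the law of the first hitting point of an arc by SLE$_\kappa(\rho_-;\rho_+)$, for $\kappa=4q/(q\pm1)$ and the weights (9). It follows from the decomposition (18), in which the screening charges of a positive Coulomb gas act as force points. Neutrality of this gas requires an exceptional speed, and its integrals converge at the speeds of the unitary minimal models.

For the Ising model, the result is the exact scaling limit (5), (6) of the lattice crossing probability with free boundary conditions. Our statements for random cluster and Potts interfaces concern the continuum models, and we prove no new lattice convergence for them. We do not treat other speeds. At other rational speeds the integrals can diverge, and at irrational speeds no neutral gas of this form exists.

## Appendix: Proof of (20)

Let $\omega(s):=[s(1+s)]^{-1/2}$. By (5), $d\Pi/dz=p^{2/3}I(z)/K$, where
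$$I(z):=\int_0^\infty\!\!\int_0^\infty\frac{(1+s+t)^{3/2}\,\omega(s)\,\omega(t)}{(z+s)^2(1-z+t)^2}\,ds\,dt .\tag{A1}$$
This function is holomorphic off $(-\infty,0]\cup[1,\infty)$, and $I(z)=I(1-z)$. Define
$$\mathcal Dh:=(1-p)^2\left[h+36\,p^{-2/3}\Big(\frac{p^{4/3}(p^{4/3}h)'}{1-p}\Big)'\right].$$
Differentiating (19) shows that
$$(\Lambda f)'=\frac{p^{2/3}}{(1-p)^2}\,\mathcal Dh\qquad\text{whenever }f'=p^{2/3}h .\tag{A2}$$
For $k=0,1,2$, the coefficient of $h^{(k)}$ in $\mathcal D$ is a polynomial of degree at most $4+k$ that is divisible by $p^k$. We show in three steps that $R:=\mathcal DI$ is constant.

**1. $R$ is single-valued.** With $x:=z+s$ and $y:=1-z+t$, we have $x+y=1+s+t$ and
$$\frac1{x^2y^2}=\frac1{(x+y)^2}\Big(\frac1{x^2}+\frac1{y^2}\Big)+\frac2{(x+y)^3}\Big(\frac1x+\frac1y\Big).$$
Euler's integral gives $G(s):=\int_0^\infty\omega(t)(1+s+t)^{-1/2}\,dt=\pi F(-s)$. Therefore
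$$I(z)=I_0(z)+I_0(1-z),\qquad I_0(z):=\int_0^\infty\omega(s)\left[\frac{G(s)}{(z+s)^2}-\frac{4G'(s)}{z+s}\right]ds .\tag{A3}$$

Rotating the ray of integration through angles up to $\pm\pi/2$ continues $I_0$ to the sector $|\arg z|\le5\pi/4$. On the negative axis, the two continuations differ by a constant multiple of the residue at $s=-z$. This residue is
$$(\omega G)'-4\omega G'=-3\,[s(1+s)]^{-2/3}\,\frac d{ds}\Big([s(1+s)]^{1/6}G(s)\Big).$$
As a function of $z$, it is a multiple of $p^{-2/3}(p^{1/6}F)'$. Because $\Lambda(p^{1/6}F)=0$, (A2) shows that $\mathcal D$ annihilates it. So $R$ has no jump across $(-\infty,0)$, and by symmetry it has none across $(1,\infty)$.

**2. $R$ is entire.** Near $s=0$, we have $\omega G=\pi s^{-1/2}+O(s^{1/2})$. Hence, uniformly in the sector,
$$I(z)=\frac{\pi^2}2\,z^{-3/2}+O(|z|^{-1/2})\qquad\text{as }z\to0 .\tag{A4}$$
Direct substitution gives $\mathcal Dz^{-3/2}=O(|z|^{-1/2})$. By Cauchy's estimates, $\mathcal D$ applied to the error term is also $O(|z|^{-1/2})$. So the singularity of $R$ at $0$ is removable, and by symmetry so is that at $1$.

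**3. $R$ is constant.** By (A3), $I_0$ is bounded for large $|z|$ in the sector, so $R$ is a polynomial. If $|\arg z-\pi/2|\le\pi/4$ and $|z|$ is large, then $|z+s|\ge C^{-1}(|z|+s)$ and $|1-z+t|\ge C^{-1}(|z|+t)$. Inserting these bounds and $(1+s+t)^{3/2}\le C[(1+s)^{3/2}+(1+t)^{3/2}]$ into (A1) gives
$$I=O(|z|^{-5/2}\log|z|).$$
Hence $R=O(|z|^{3/2}\log|z|)$ on the positive imaginary axis, and $\deg R\le1$. Because $R(z)=R(1-z)$, it is constant.

It now follows from (A2) that $(\Lambda\Pi)'$ is a constant multiple of $p^{2/3}/(1-p)^2$, which is the integrand of (2). Integrating (A4) gives $\Pi\sim3\pi^2z^{1/6}/K$, and together with Cauchy's estimates this gives $\Lambda\Pi\to0$ as $z\to0$. Finally, $\Pi(1-z)=1-\Pi(z)$ and $\Lambda1=1$, so $\Lambda\Pi\to1$ as $z\to1$. Therefore $\Lambda\Pi=P_{\rm alt}$. ∎
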